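\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\LogDCFL}{\textsc{LogDCFL}}
\newcommand{\Logspace}{\textsc{Logspace}}
\newcommand{\NLogspace}{\textsc{NLogspace}}
\newcommand{\Ptime}{\textsc{Ptime}}
\newcommand{\Open}{\mathtt{open}}
\newcommand{\Close}{\mathtt{close}}
\newcommand{\Read}{\mathtt{read}}
\newcommand{\Body}{\mathtt{Body}}
\newcommand{\Call}{\mathtt{Call}}
\newcommand{\Eval}{\mathtt{Eval}}
\newcommand{\op}{\mathit{op}}
\newcommand{\TT}[1]{\mathtt{#1}}
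\newcommand{\p}{\mathbin{\bullet}}
\newcommand{\flow}{\leftharpoonup}
\newcommand{\sflow}{\leftrightharpoons}

\begin{document}

\title{Pushdown Stacks and Unambiguous Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every deterministic context-free language, and more generally every language in \LogDCFL, is decided by an unambiguous machine in polynomial time and space $O(\log^{3/2}n)$.
To our knowledge, the exponent $2$ obtained in 1965 had not been lowered before, even for non-deterministic machines with unlimited time.
In the unification algebra, the new bound applies to isometric observations with a stack whose degree of nilpotency is polynomial.

The proof keeps a word available without storing it: the word is guessed each time it is needed, and the guesses are checked later in memory that already holds other data.
The same method simulates $t$ steps of a random access machine in unambiguous space $O(\sqrt t\,\log^2t)$.
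Hence some context-sensitive language requires nearly quadratic time on such machines.
\end{abstract}

\maketitle

\section*{Introduction}

\subsection*{Implicit Complexity and the Cost of a Stack}
The geometry of interaction executes a program by moving a token through it, so the memory needed is essentially the size of the token~\cite{ADV21}.
Aubert and Bagnol~\cite{AB18} used this idea to characterize \Logspace{} and \NLogspace{} inside an algebra based on unification.
Their programs, called \emph{observations}, handle a token made of a fixed number of pointers.
With Seiller, they showed that unary function symbols give the token a stack, and that observations then capture \Ptime~\cite{ABS16}.
The relation between this setting and pushdown systems is one of the directions left for study in~\cite{AB18}.

These characterizations isolate computational principles, and one would like to compare their strength.
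We compare a stack with non-determinism.
If a deterministic token carries a stack for polynomially many steps, how much memory does a non-deterministic machine need in order to do without that stack?

\subsection*{Deterministic Context-Free Languages}
This is an old question of complexity theory.
Sudborough~\cite{Sud78} proved that deterministic machines with a stack, logarithmic work space and polynomial time accept exactly the class \LogDCFL{} of languages that reduce in logarithmic space to a deterministic context-free language.
Whether \LogDCFL{} is contained in \NLogspace{} is open.

Lewis, Stearns and Hartmanis~\cite{LSH65} gave the space bound $O(\log^2n)$ in 1965.
S.~Cook~\cite{Coo79} later achieved this bound in polynomial time (see also~\cite{BCMV83}).
The square comes from a recursion of depth $O(\log n)$ that keeps $O(\log n)$ bits at each level.
We know of no earlier bound $O(\log^{2-\varepsilon}n)$ with $\varepsilon>0$, deterministic or not.

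\subsection*{Reusing Memory}
The tree evaluation problem, which belongs to \LogDCFL, was proposed as a case where this accumulation of memory might be provably necessary~\cite{CMWBS12}.
J.~Cook and Mertz~\cite{CM24} solved it in space $O(\log n\log\log n)$, by letting all levels of the recursion work in the same registers.
Williams~\cite{Wil25} deduced that multitape Turing machines running in time $t$ can be simulated in space $O(\sqrt{t\log t})$, and left the case of random access machines open.

In tree evaluation, the recursive calls are known in advance.
In the simulation of a stack or of a random access memory, the argument of a call depends on the results of the previous ones.
We show how non-determinism allows memory to be shared in this situation too.

\subsection*{Contribution and Outline of the Article}
Our main result is that every language in \LogDCFL{} is decided unambiguously in polynomial time and space $O(\log^{3/2}n)$.
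In other words, the stack can be traded for non-determinism and $O(\sqrt{\log n})$ pointers.
Our simulations do use non-determinism, and we claim no new deterministic space bound.

Section~\ref{sec_programs} defines recursive programs and turns a pushdown computation into such a program of logarithmic depth, following classical ideas.

Section~\ref{sec_cells} contains the new construction.
We introduce \emph{virtual cells}, which replace a stored word by a short tag, and prove a general theorem on the evaluation of recursive programs (Theorem~\ref{thm_eval}).

Section~\ref{sec_space} applies this theorem to pushdown machines (Theorem~\ref{thm_main}), to observations with a stack (Theorem~\ref{thm_obs}) and to random access machines (Theorem~\ref{thm_ram}).
The last application covers first-order unification itself.

\section{Recursive Programs and Pushdown Machines}
\label{sec_programs}

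\subsection{Recursive Programs}

\begin{nota}
Machines have read-only access to an input word $W$ of length $n$, which is not counted in their space.
Logarithms are in base $2$.
We work with binary words of a length $w\geq\log n$ that depends on $n$.
A family of functions on such words is \emph{elementary} if a single deterministic algorithm computes it in space $O(w)$ and time polynomial in $n$ and $w$.
This algorithm is given $W$, the numerical parameters, the indices of the function and its arguments.
\end{nota}

\begin{defi}[unambiguous computation]
A non-deterministic machine computes a value \emph{unambiguously} if exactly one of its runs does not abort, and this run outputs the value.
Bounds on time and space apply to all runs.
A language is \emph{decided unambiguously} if its characteristic function is computed in this way.
\end{defi}

Such a language and its complement are both accepted, within the same bounds, by non-deterministic machines with at most one accepting run.

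\begin{defi}[recursive program]
\label{def_program}
Let $k\geq1$ be a constant.
A \emph{recursive program} of depth $D\geq1$ and word length $w\geq\log D$, with $k$ calls per level, consists of elementary functions
\[F_0,\ \alpha_{\ell,i}:\{0,1\}^w\to\{0,1\}^w,\qquad
\beta_{\ell,i}:\{0,1\}^w\times\{0,1\}^w\to\{0,1\}^w\]
for $1\leq\ell\leq D$ and $1\leq i\leq k$.
It defines functions $F_1,\dots,F_D$ by $F_\ell(x_0):=x_k$, where for $i=1,\dots,k$
\begin{equation}
\label{eq_program}
a_i=\alpha_{\ell,i}(x_{i-1}),\qquad b_i=F_{\ell-1}(a_i),\qquad x_i=\beta_{\ell,i}(x_{i-1},b_i).
\end{equation}
\end{defi}

Any otherwise elementary algorithm that makes at most $k$ calls to $F_{\ell-1}$, and keeps $w$ bits across each call, fits this format.
The word $x_i$ is its memory after the $i$-th call, and $\beta_{\ell,k}$ also finishes the computation.
If there are fewer than $k$ calls, we add dummy ones and ignore their results.

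\begin{defi}[width]
A function on $\{0,1\}^w$ has \emph{width} $\sigma\leq w$ if it depends only on the first $\sigma$ bits of its argument, and all bits of its values after the $\sigma$-th are zero.
\end{defi}

\subsection{Pushdown Machines}

\begin{defi}[pushdown machine]
A \emph{pushdown machine with $s$-bit states} has $\{0,1\}^s$ as its set of states and a fixed finite stack alphabet.
Each state is of one of two kinds.
\begin{itemize}
\item A \emph{push state} determines a symbol to be pushed and the next state.
\item A \emph{pop state} removes the top symbol, and determines the next state as a function of that symbol.
\end{itemize}
These data are computed from the state and from $W$ in space $O(s)$ and time polynomial in $n$ and $s$.

A configuration is a pair $(y,S)$ of a state and a stack, written from bottom to top.
It is \emph{blocked} if $y$ is a pop state and $S$ is the empty stack $\varepsilon$.
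The \emph{$t$-run} from $(y,S)$ is the computation from this configuration, stopped after $t$ steps or as soon as it is blocked.
\end{defi}

A deterministic Turing machine with work space $s\geq\log n$ and an auxiliary stack can be put in this form, with $O(s)$-bit states and a constant slowdown.
The state records the finite control, the work tapes and the head positions.
A bottom marker is pushed first, the top symbol is inspected by popping it and pushing it back, and a halting state pushes forever without changing.

Large stacks will be described by the computations that produced them.
This idea comes from the parallel algorithms of Klein and Reif~\cite{KR88} and of Dymond and Ruzzo~\cite{DR00}.
We prove the version that we need.

\begin{defi}[piece]
A \emph{piece of rank $\ell$} is a triple $\pi=(x,u,i)$ such that $x$ is a state, $0\leq u\leq2^\ell$, and the $u$-run from $(x,\varepsilon)$ ends with a stack of height at least $i$.
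We write $[\pi]$ for the bottom $i$ symbols of that stack.
The piece is \emph{empty} if $i=0$.
For a list $\Lambda$ of pieces, $[\Lambda]$ is the concatenation of the corresponding stacks.
\end{defi}

\begin{defi}[summary]
The \emph{summary} of a run is the tuple $(t^*,y^*,h^*,t^\circ,y^\circ,h^\circ)$.
Here $t^*$ is the number of steps made, and $y^*$ and $h^*$ are the final state and stack height.
The number $h^\circ$ is the least height during the run, $t^\circ$ is the first time at which it is reached, and $y^\circ$ is the state at that time.
\end{defi}

\begin{lem}[final stack]
\label{lem_stack}
Let $(x,u,i)$ be a piece of rank $\ell$ and let $t\leq2^\ell$.
The $t$-run from $(y,[x,u,i])$ ends with the stack
\[[x,u,h^\circ]\ [y^\circ,\,t^*-t^\circ,\,h^*-h^\circ],\]
and both triples are pieces of rank $\ell$.
\end{lem}

\begin{proof}
The bottom $h^\circ$ symbols are never popped, and they form the whole stack at time $t^\circ$.
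From that time on, the machine therefore performs on top of them the first $t^*-t^\circ$ steps of the computation from $(y^\circ,\varepsilon)$.
\end{proof}

\begin{prop}[pushdown machines as recursive programs]
\label{prop_pushdown}
Consider a pushdown machine with $s$-bit states, where $s\geq\log n$, and let $D\geq1$.
There is a recursive program of depth $D$ and word length $O(s+D)$, with $12$ calls per level, that has the following property.
For every $\ell\leq D$, piece $\pi$ of rank $\ell$, state $y$ and $t\leq2^\ell$, the word $F_\ell(\pi,y,t)$ is the summary of the $t$-run from $(y,[\pi])$.
\end{prop}

\begin{proof}
The function $F_0$ simulates at most two steps, so it is elementary.
Suppose that $F_\ell$ has the property.

We first describe a subroutine.
It takes a list $\Lambda$ of pieces of rank $\ell$, a state $y$ and a number $t\leq2^{\ell+1}$.
It returns the summary of the $t$-run from $(y,[\Lambda])$ and a list of pieces of rank $\ell$ that represents the final stack.
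Empty pieces are always discarded from the list, so we can tell when the current configuration is blocked.
While it is not blocked and $r>0$ steps remain to be made, the subroutine does the following.
\begin{enumerate}
\item Remove the top piece $\pi$ from the list. If the list is empty, take $\pi=(y,0,0)$.
\item Call $F_\ell(\pi,y,\min(r,2^\ell))$.
\item Append the two pieces of Lemma~\ref{lem_stack} to the list, replace $y$ by $y^*$ and subtract $t^*$ from $r$.
\end{enumerate}
Each call describes the next segment of the true run.
Its heights are shifted by the total length of the pieces below $\pi$, and its times by the number of steps already made.
The summary of the whole run is updated from these shifted values after each call.

Say that a call is \emph{full} if it makes all the steps requested.
There are at most two full calls.
Each lengthens the list by at most one, since the first appended piece is empty when $\pi$ is.
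A call that is not full has $h^*=h^\circ=0$ and appends nothing.
Thus it either shortens the list, or is made on the empty list and ends the loop.
The subroutine therefore makes at most $2+(|\Lambda|+2)+1$ calls, and its list never has more than $|\Lambda|+2$ pieces.

To compute $F_{\ell+1}((x,u,i),y,t)$, we first apply the subroutine to the empty list, $x$ and $u$.
This gives at most two pieces of rank $\ell$.
We keep the bottom $i$ symbols by decreasing the last components of these pieces, and apply the subroutine to the resulting list, $y$ and $t$.
This takes at most $5+7$ calls, and stores a constant number of states and of $O(D)$-bit integers.

Arguments that do not satisfy the hypotheses need not be recognized.
We make $F_{\ell+1}$ total by returning the zero word if any of the above bounds is exceeded.
\end{proof}

\section{Cells, Registers and Faithfulness}
\label{sec_cells}

The usual evaluation of a recursive program takes space $O(Dw)$.
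This section proves the following bound.

\begin{thm}[evaluation]
\label{thm_eval}
Consider a recursive program of depth $D$ and word length $w$.
Let $d$ divide $D$, and suppose that $F_d,F_{2d},\dots,F_D$ have width $\sigma$.
Then $F_D$ is computed unambiguously in space
\[O\Big(d\,w+\frac Dd\,\sigma+D\log(Dw)\Big)\]
and time $2^{O(D)}(nw)^{O(1)}$.
\end{thm}

Every function has width $w$, so the theorem applies to every program with $\sigma=w$.
Its proof is given at the end of Section~\ref{sec_sharing}.

\subsection{Representing Memory: Virtual Cells}

\begin{nota}
Let $\rho:=2^{\lceil\log(D+1)\rceil}$ and $m:=\lceil w/\log\rho\rceil$.
We identify a word of $\{0,1\}^w$ with the vector of its $m$ digits in base $\rho$.
We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the Euclidean inner product and norm.
A \emph{register} is a variable with values in $\mathbb Z^m$.
\end{nota}

\begin{defi}[virtual cell]
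\label{def_cell}
A \emph{virtual cell} $C$ consists of two integer variables, a \emph{tag} $\tau$ and a \emph{counter} $\nu$.
It is attached to a register $z$, to which other cells may be attached as well.
It supports three operations.
\begin{itemize}
\item $\Open(C,v)$, for a word $v$: set $\tau\gets2\langle z,v\rangle$ and $\nu\gets0$.
\item $\Read(C)$: guess a word $g\in\{0,1\}^w$, set
\[z\gets z+g,\qquad\tau\gets\tau+\|g\|^2,\qquad\nu\gets\nu+1,\]
and return $g$.
\item $\Close(C,v)$, for a word $v$: abort unless
\begin{equation}
\label{eq_test}
\tau-2\langle z,v\rangle+\nu\|v\|^2=0,
\end{equation}
then set $z\gets z-\nu v$.
\end{itemize}
\end{defi}

The word $v$ is not stored when the cell is opened.
The user of the cell must compute it a second time in order to close it.

\begin{defi}[life, faithfulness]
A \emph{life} of a cell consists of an opening, the reads that follow it, and the next closing.
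It is \emph{faithful} if the opening word, the closing word and all the guessed words are equal.
\end{defi}

A faithful life adds $v$ to its register $\nu$ times and then subtracts $\nu v$, so its net effect on the register is zero.

\begin{lem}[binding]
\label{lem_binding}
Consider a life that is opened and closed with the same word $v$.
Suppose that the operations of other cells during this life have zero net effect on its register.
Then, whatever the initial content of the register, the test~\eqref{eq_test} succeeds if and only if the life is faithful.
\end{lem}

\begin{proof}
Let $z_0$ be the content of the register at the opening, and let $g_1,\dots,g_\nu$ be the guesses.
At the closing, $z=z_0+\sum_ig_i$ and $\tau=2\langle z_0,v\rangle+\sum_i\|g_i\|^2$.
The left-hand side of~\eqref{eq_test} is thus
\[\sum_i\big(\|g_i\|^2-2\langle g_i,v\rangle+\|v\|^2\big)=\sum_i\|g_i-v\|^2.\qedhere\]
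\end{proof}

\begin{exa}
Take $m=1$, $z=5$ and $v=3$, so that the opening sets $\tau=30$.
Two correct reads give $z=11$ and $\tau=48$, and the test finds $48-66+18=0$.
The wrong reads $2$ and $4$ also give $z=11$, but then $\tau=50$ and the run aborts.
\end{exa}

\subsection{Running a Program on Virtual Cells}

We fix a program and numbers $d$ and $\sigma$ as in Theorem~\ref{thm_eval}.

\begin{defi}[layout]
There are $d$ \emph{banks} of $3k$ registers each.
Every level $\ell\in\{1,\dots,D\}$ has its own $3k$ virtual cells $A_i,B_i,X_i$, for $1\leq i\leq k$.
They are attached one-to-one to the registers of bank number $\ell\bmod d$.

A level $\ell>0$ divisible by $d$ also has two \emph{real cells} $I_\ell$ and $O_\ell$, each made of $\sigma$ bits of ordinary memory.
Opening a real cell with a word stores the first $\sigma$ bits of that word.
Reading it returns these bits, padded with zeros.
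\end{defi}

The evaluation follows~\eqref{eq_program}, and then goes through the same computations in reverse order to close the cells.
This is Bennett's order for reversible computation~\cite{Ben89}.

\begin{defi}[evaluation procedures]
Let $\op$ stand for $\Open$ or $\Close$.
For $\ell\geq1$, the procedure $\Body_\ell(X_0,Y,\op)$ takes two cells $X_0$ and $Y$ as parameters, and uses the virtual cells of level $\ell$ as follows.
\begin{tabbing}
\qquad\=\qquad\=\kill
\>\textbf{for} $i=1,\dots,k$ \textbf{do}\\
\>\>$\Open\big(A_i,\ \alpha_{\ell,i}(\Read(X_{i-1}))\big)$\\
\>\>$\Call_{\ell-1}(A_i,B_i,\Open)$\\
\>\>$\Open\big(X_i,\ \beta_{\ell,i}(\Read(X_{i-1}),\Read(B_i))\big)$\\
\>$\op\big(Y,\ \Read(X_k)\big)$\\
\>\textbf{for} $i=k,\dots,1$ \textbf{do}\\
\>\>$\Close\big(X_i,\ \beta_{\ell,i}(\Read(X_{i-1}),\Read(B_i))\big)$\\
\>\>$\Call_{\ell-1}(A_i,B_i,\Close)$\\
\>\>$\Close\big(A_i,\ \alpha_{\ell,i}(\Read(X_{i-1}))\big)$
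\end{tabbing}
The procedure $\Call_\ell$ is defined by
\[\Call_\ell(X,Y,\op):=
\begin{cases}
\Body_\ell(X,Y,\op)&\text{if $d$ does not divide $\ell$,}\\
\op\big(Y,\ \Eval_\ell(\Read(X))\big)&\text{if $d$ divides $\ell$.}
\end{cases}\]
Finally, $\Eval_0(a)$ computes $F_0(a)$ directly.
For $\ell>0$ divisible by $d$, the procedure $\Eval_\ell(a)$ opens $I_\ell$ with $a$, runs $\Body_\ell(I_\ell,O_\ell,\Open)$ and returns $\Read(O_\ell)$.
\end{defi}

\begin{rem}
\label{rem_reads}
The order of the operations does not depend on the guesses, and at most one execution of $\Body_\ell$ is in progress at any time for each $\ell$.
An execution of $\Body_\ell$ reads its parameter $X_0$ four times.
It follows that a life contains at most eight reads.
\end{rem}

\subsection{Independence from the Registers: Faithfulness}
\label{sec_sharing}

Two inductions are involved in the proof of correctness.
Within $d$ consecutive levels, cells have distinct registers, and we can prove them faithful in the order in which their values are defined.
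Deeper levels reuse these registers.
However, they take their argument from a real cell, so they restore the registers even if that argument was wrongly guessed.

\begin{prop}[faithfulness]
\label{prop_faithful}
Let $j\leq D$ be a multiple of $d$.
For every word $a$ and every initial content of the registers, $\Eval_j(a)$ has exactly one run that does not abort.
In this run all lives are faithful, the result is $F_j(a)$, and the registers end with their initial content.
\end{prop}

\begin{proof}
We use induction on $j$.
The case $j=0$ is immediate, so let $j>0$.
Call a level $\ell$ \emph{current} if $j-d<\ell\leq j$.
We first consider an arbitrary run of $\Eval_j(a)$ that does not abort.

\medskip\noindent\emph{No interference.}
Consider a life of a cell $C$ of a current level.
The current levels use different banks, so any other cell that touches the register of $C$ in this run has level at most $j-d$.
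Such cells are used only inside executions of $\Eval_{j-d}$.
These executions contain no operation on $C$, so each lies entirely inside or entirely outside the life.
By the induction hypothesis, each restores the registers, whatever its argument.
Lemma~\ref{lem_binding} therefore gives:
\begin{itemize}
\item[$(*)$] a life of a cell of a current level is faithful as soon as it is opened and closed with the same word.
\end{itemize}

\medskip\noindent\emph{Correctness.}
Consider an execution of $\Body_\ell(X_0,Y,\op)$ with $\ell$ current, or of $\Call_\ell(X_0,Y,\op)$ with $\ell=j-d$.
We prove the following claim by induction on $\ell$.
\begin{itemize}
\item[$(**)$] If all reads of $X_0$ in this execution return the same word $x_0$, then $\op$ is applied to $Y$ with the word $F_\ell(x_0)$, and all lives of cells of level at most $\ell$ in this execution are faithful.
\end{itemize}
For $\ell=j-d$, this follows from the induction hypothesis on $\Eval_{j-d}$.

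Let $\ell$ be current, and define $a_i,b_i,x_i$ from $x_0$ by~\eqref{eq_program}.
Suppose that all reads of $X_{i-1}$ in the execution return $x_{i-1}$, which holds for $i=1$.
We deduce the following in turn.
\begin{enumerate}
\item The cell $A_i$ is opened and closed with $a_i$. By $(*)$, all its reads return $a_i$.
\item Claim $(**)$ at level $\ell-1$ then applies to both $\Call_{\ell-1}(A_i,B_i,\Open)$ and $\Call_{\ell-1}(A_i,B_i,\Close)$. The lives of lower levels in these calls are faithful, and $B_i$ is opened and closed with $b_i$. By $(*)$, all its reads return $b_i$.
\item The cell $X_i$ is thus opened and closed with $x_i$. By $(*)$, all its reads return $x_i$.
\end{enumerate}
By induction on $i$, these conclusions hold for all $i\leq k$.
In particular the read of $X_k$ returns $x_k=F_\ell(x_0)$, which proves $(**)$.

All reads of the real cell $I_j$ return the same word, whose first $\sigma$ bits are those of $a$.
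We can therefore apply $(**)$ to $\Body_j(I_j,O_j,\Open)$.
As $F_j$ has width $\sigma$, the result is $F_j(a)$.
All lives are faithful, so the registers are restored.

\medskip\noindent\emph{Uniqueness and existence.}
We have shown that in a run that does not abort, each read returns the word with which its cell was opened.
This rule determines all the guesses, so there is at most one such run.

Conversely, follow this rule and disregard the tests for a moment.
The cells then behave like ordinary variables.
Each closing repeats the computation of the corresponding opening on the same values, so all lives are faithful.
The executions of $\Eval_{j-d}$ follow the same rule, so by induction they pass their tests and restore the registers.
Lemma~\ref{lem_binding} then shows that the tests of the current levels succeed as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_eval}]
We set all registers to zero and run $\Eval_D$.
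In the unique run given by Proposition~\ref{prop_faithful}, a register always contains the sum of the words read so far in the unfinished lives of its cells.
At most $D$ cells are attached to it, so by Remark~\ref{rem_reads} its coordinates stay in $[0,8D\rho]$.
We make the machine abort whenever a coordinate leaves this interval, which does not affect that run.

The memory of the machine consists of four parts.
\begin{itemize}
\item There are $3kd$ registers. Each takes $O(m\log(D\rho))=O(w)$ bits, because $D<\rho\leq2D$ and $\log D\leq w$.
\item There are $2D/d$ real cells of $\sigma$ bits.
\item Each level has $3k$ tags and counters, and a constant amount of control information. A tag is at most $16mD\rho^2+8m\rho^2$, so each level takes $O(\log(Dw))$ bits.
\item A work area of $O(w)$ bits holds the words just read and serves to compute elementary functions and inner products. Nothing in it needs to survive a call to $\Body$, so all levels use the same area.
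\end{itemize}
The sum is the announced space bound.
An execution of $\Body_\ell$ makes $2k$ calls, so there are $O((2k)^D)$ operations in all, each taking time polynomial in $n$, $w$ and $D$.
\end{proof}

\section{Stacks, Wirings and Unambiguous Space}
\label{sec_space}

\subsection{Eliminating the Stack}

\begin{thm}[stack elimination]
\label{thm_main}
Let $s\geq\log n$ and $T\geq2$.
The last state of the $T$-run of a pushdown machine with $s$-bit states, from a given state and the empty stack, is computed unambiguously in space
\[O\big((s+\log T)\sqrt{\log T}\big)\]
and time polynomial in $T$, $s$ and $n$.

In particular, every language in \LogDCFL, and so every deterministic context-free language, is decided unambiguously in polynomial time and space $O(\log^{3/2}n)$.
\end{thm}

\begin{proof}
Let $d:=\lceil\sqrt{\log T}\,\rceil$ and $D:=d^2$, so that $T\leq2^D$ and $D=O(\log T)$.
Take the program of Proposition~\ref{prop_pushdown}, with word length $w=\Theta(s+D)$.
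If $y$ is the given state, the state we want is a component of $F_D((y,0,0),y,T)$.
Theorem~\ref{thm_eval}, with $\sigma=w$, computes it in time $2^{O(D)}(nw)^{O(1)}$ and space
\[O\big(dw+d^2\log(Dw)\big).\]
This is $O(dw)$, since $D=O(w)$ and $d=O(\sqrt w)$.

By~\cite{Sud78}, a language in \LogDCFL{} is accepted by a deterministic machine with an auxiliary stack, logarithmic work space and polynomial time.
This gives the second statement, with $s=O(\log n)$ and $T=n^{O(1)}$.
\end{proof}

\subsection{Soundness of Observations with a Stack}

We recall what we need from~\cite{AB18}.
A \emph{flow} $t\flow u$ is a pair of first-order terms with the same variables.
It sends each closed instance $\theta u$ to $\theta t$, and all other closed terms to $0$.
Flows are composed by unification, in agreement with this action, and $(t\flow u)^\dagger:=u\flow t$.
A \emph{wiring} is a linear combination of flows, and all our coefficients will be positive integers.
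Such a wiring is zero exactly when it sends every closed term to $0$.

A sum of flows is \emph{isometric} if no two of its left-hand sides, and no two of its right-hand sides, have a common closed instance.
An isometric wiring $F$ acts on closed terms as a partial injection, with inverse $F^\dagger$.

Let $\p$ be a binary symbol associating to the right, and write $t\sflow u$ for $(t\flow u)+(u\flow t)$.
Given distinct \emph{position constants} $\TT p_0,\dots,\TT p_n$, a word $W=\TT c_1\cdots\TT c_n$ over $\Sigma$ is represented by the isometric wiring
\[\overline W:=\sum_{i=0}^n\ (\TT c_i\p\TT r\p x)\p(\TT p_i\p y)\ \sflow\ (\TT c_{i+1}\p\TT l\p x)\p(\TT p_{i+1}\p y),\]
where $\TT c_0=\star$ and indices are taken modulo $n+1$.
As in~\cite{ABS16}, we represent a stack by a string of unary symbols, its top being outermost.

\begin{defi}[stack observation]
A \emph{stack observation} with $N\geq1$ pointers is a finite sum $\phi$ of flows
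\[(\TT c'\p\TT d'\p\TT q'\p u'(z))\p(x_1\p\cdots\p x_N\p y)\ \flow\
(\TT c\p\TT d\p\TT q\p u(z))\p(x_{\kappa(1)}\p\cdots\p x_{\kappa(N)}\p y).\]
Here $\TT c,\TT c'\in\Sigma\cup\{\star\}$ and $\TT d,\TT d'\in\{\TT l,\TT r\}$, while $\TT q,\TT q'$ are state constants, $u,u'$ are possibly empty strings of unary symbols, and $\kappa$ is a permutation.

The observation \emph{accepts} $W$ if $\phi\overline W$ is nilpotent.
It has \emph{polynomial degree} if there is a polynomial $P$, with positive integer coefficients, such that $(\phi\overline W)^{P(n)}=0$ for every accepted word $W$ of length $n$.
\end{defi}

\begin{thm}[space soundness]
\label{thm_obs}
The language of an isometric stack observation of polynomial degree is decided unambiguously in polynomial time and space $O(\log^{3/2}n)$.
\end{thm}

Nilpotency concerns all initial stacks, so we first reduce it to polynomially many tests.
The next lemma plays the role of the separating space of~\cite{AB18}.
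Let $H$ be the greatest length of a string $u$ or $u'$ in $\phi$.
Let $E$ be the set of terms
\[(\TT c\p\TT d\p\TT q\p v(\star))\p(\TT p_{i_1}\p\cdots\p\TT p_{i_N}\p\star)\]
in which $\TT c\in\Sigma\cup\{\star\}$, $\TT d\in\{\TT l,\TT r\}$, $\TT q$ is a state of $\phi$, and $v$ is a string of at most $H$ unary symbols of $\phi$.
It has $O((n+1)^N)$ elements.

\begin{lem}[short stacks]
\label{lem_short}
Let $\phi$ be an isometric stack observation, $F:=\phi\overline W$ and $r\geq1$.
If $F^{2r}\neq0$, then $F^r(t)\neq0$ or $(F^\dagger)^r(t)\neq0$ for some $t\in E$.
\end{lem}

\begin{proof}
Take closed terms $t_0,\dots,t_{2r}$ with $t_{i+1}=F(t_i)$.
They have the form
\[t_i=(\TT c\p\TT d\p\TT q\p v_i(b))\p(a_1\p\cdots\p a_N\p e),\]
where $v_i$ is a string of unary symbols of $\phi$, the term $b$ does not begin with such a symbol, and $b$ and $e$ do not depend on $i$.
Let $\mu$ be the least length of a $v_i$.

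A step rewrites at most the top $H$ symbols of the stack.
Hence the subterm made of $b$ and the bottom $\max(\mu-H,0)$ symbols is common to all the $t_i$, and always lies within the term matched by the variable $z$.
Likewise, $e$ and those $a_j$ that are not among $\TT p_0,\dots,\TT p_n$ are only ever matched by variables.
Throughout the sequence, replace that subterm and $e$ by $\star$, and those $a_j$ by $\TT p_0$.
The same flows still apply, and a term $t_i$ with $|v_i|=\mu$ becomes an element of $E$.
At least $r$ steps follow it or at least $r$ steps precede it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_obs}]
Let $F:=\phi\overline W$ and $r:=P(n)$.
If $W$ is accepted, then $F^r=0$ and $(F^\dagger)^r=0$.
If it is not, then $F^{2r}\neq0$.
By Lemma~\ref{lem_short}, $W$ is therefore accepted exactly when $F^r(t)=(F^\dagger)^r(t)=0$ for all $t\in E$.

Each of these tests is performed by a pushdown machine.
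Its state holds $\TT c,\TT d,\TT q$, the indices of the $N$ positions and a counter up to $r$, which makes $O(\log n)$ bits.
By isometry, at most one flow applies at each stage, and it is found by inspecting at most $H$ symbols of the stack.
One application of $F$ or $F^\dagger$ thus takes a constant number of steps.
We perform the tests one after the other, using Theorem~\ref{thm_main}.
\end{proof}

\subsection{Beyond Stacks: Random Access and Unification}

Theorem~\ref{thm_eval} saves more when $\sigma$ is much smaller than $w$.
This happens when we compose algorithms that have a large memory but ask short questions.
The usual composition of $h$ algorithms with $w$ bits of memory takes space $O(hw)$.

\begin{prop}[composition]
\label{prop_comp}
Let $h,e\geq1$ and $w\geq\max(\sigma,\log(h(e+2)))$.
Let $G_0,\dots,G_h$ be functions from $\{0,1\}^\sigma$ to itself.
Suppose that $G_0$ is elementary and that
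\[G_{i+1}(a)=\mathit{out}_i\big(S_i^{2^e}(\mathit{in}_i(a))\big),\qquad
S_i(u)=\mathit{next}_i\big(u,G_i(\mathit{ask}_i(u))\big),\]
where $u$ ranges over $\{0,1\}^w$, the exponent denotes iteration, and $\mathit{in}_i,\mathit{ask}_i,\mathit{next}_i,\mathit{out}_i$ are elementary.
Then $G_h$ is computed unambiguously in space
\[O\big(ew+h\sigma+he\log(hew)\big).\]
\end{prop}

\begin{proof}
Let $d:=e+2$ and $D:=hd$.
Let $F_{id}$ be $G_i$, viewed as a function of width $\sigma$ on $\{0,1\}^w$.
For $i<h$ and $0\leq r\leq e$, let $F_{id+1+r}:=S_i^{2^r}$.
Each function in this sequence is obtained by at most two calls to the previous one.
We therefore have a recursive program to which Theorem~\ref{thm_eval} applies.
\end{proof}

\begin{defi}[random access machine]
A \emph{random access machine} running in time $t$ is a deterministic machine whose addresses, memory words and processor state have $O(\log t)$ bits.
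An instruction reads or writes at most one memory location, whose address is determined by the processor state.
This address and the effect of the instruction are computable in space $O(\log t)$.
The memory initially holds the input, followed by zeros.
\end{defi}

\begin{thm}[random access]
\label{thm_ram}
Let $t=t(n)\geq n$ be computable in space $O(\sqrt t)$.
A language decided by a random access machine in time $t$ is decided unambiguously in space $O(\sqrt t\,\log^2t)$.
\end{thm}

\begin{proof}
We may assume $t\geq2$.
Let $e:=\lceil\frac12\log t\rceil$, $b:=2^e-1$ and $h:=\lceil t/b\rceil$, and let the machine idle once it has halted.
For an address $a$, let $G_i(a)$ consist of the content of $a$ and the processor state after $ib$ steps.
We can take $\sigma=O(\log t)$, and $G_0$ is elementary.

To compute $G_{i+1}(a)$, we maintain a word $u$ that holds $a$, a step counter, a processor state and a table of at most $2^e$ pairs (address, content).
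The first application of $S_i$ asks for $G_i(a)$, loads the processor state and enters the content of $a$ in the table.
Each of the next $b$ applications simulates one instruction.
It asks $G_i$ about the address that this instruction accesses, and uses the answer unless the address is in the table, in which case it uses the table.
Writes are recorded in the table.
At the end, $G_{i+1}(a)$ can be read off $u$.

Thus $w=O(\sqrt t\log t)$, $e=O(\log t)$ and $h=O(\sqrt t)$.
Proposition~\ref{prop_comp} computes $G_h(0)$, and so the final processor state, in space $O(\sqrt t\log^2t)$.
\end{proof}

Unlike that of Theorem~\ref{thm_main}, this simulation does not run in polynomial time.

\begin{cor}[time lower bound]
Some context-sensitive language is not decided by any random access machine in time $O(n^2/\log^5n)$.
\end{cor}

\begin{proof}
The context-sensitive languages are those accepted in non-deterministic linear space~\cite{Kur64}.
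By Theorem~\ref{thm_ram}, a language decided within the stated time is accepted in non-deterministic space $O(n/\sqrt{\log n})$.
The latter class is strictly smaller by the non-deterministic space hierarchy theorem, which follows from closure under complement~\cite{Imm88,Sze88}.
\end{proof}

\begin{cor}[unification and arbitrary flows]
The following problems are decided unambiguously in space $\sqrt n\,(\log n)^{O(1)}$ on inputs of length $n$.
\begin{enumerate}
\item Given two first-order terms, decide whether they are unifiable.
\item For a fixed isometric wiring $F$, given a closed term $t$ and an integer $r$ in unary, decide whether $F^r(t)=0$.
\end{enumerate}
\end{cor}

\begin{proof}
By Theorem~\ref{thm_ram}, it suffices to solve both problems in time $n(\log n)^{O(1)}$ on a random access machine.
For the first, we parse the terms into a graph and use the linear-time algorithm of Paterson and Wegman~\cite{PW78}.
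For the second, we keep one node for each distinct subterm, using a balanced search tree indexed by the head symbol and the children.
Equality of subterms is then equality of nodes.
An application of $F$ inspects and creates a constant number of nodes, so it takes time $O(\log n)$.
\end{proof}

\section*{Conclusion}

\subsection*{Related Works}
Computing in memory that holds other data, and restoring it afterwards, is the subject of catalytic computation~\cite{BCKLS14}.
Sharing such memory between the levels of a recursion is the idea of J.~Cook and Mertz~\cite{CM24}, whose algorithm is the closest result to Theorem~\ref{thm_eval}.
A recent variant is given in~\cite{HPR26}.
For tree evaluation, the Cook--Mertz bound is deterministic and smaller than ours, while Theorem~\ref{thm_main} covers all of \LogDCFL.
Their algorithm computes on masked values by polynomial interpolation.
A virtual cell gives the value itself, which can then serve as the argument of the next call.

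The test of Lemma~\ref{lem_binding} has several ancestors.
Forcing vectors to be equal by a sum of squares goes back to Behrend~\cite{Beh46}.
Pyne, Sheffield and Wang~\cite{PSW25} showed, through extremal graphs, that two parties can test equality on a shared occupied memory with very few free bits.
Checking a sequence of reads only at its end is the principle of offline memory checking~\cite{BEGKN94}, where the checker relies on secret random bits.
What we add is Proposition~\ref{prop_faithful}.
These tests remain sound when the words being tested are themselves computed from unchecked guesses, and one stored argument every $d$ levels is enough to let the registers be reused.
The final balance between $d$ and $D/d$ resembles the one in the derandomization of Saks and Zhou~\cite{SZ99}.

The division of time into blocks in Theorem~\ref{thm_ram} is classical, and is also the starting point of Williams~\cite{Wil25}.
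His simulation is deterministic, and he notes that it extends to random access when the sequence of addresses is oblivious.
For unrestricted access, the classical simulation of Paul and Reischuk~\cite{PR81} saves a logarithmic factor.
Theorem~\ref{thm_ram} reaches the exponent $1/2$ for unrestricted access, at the price of unambiguous non-determinism.

\subsection*{Future Directions}
The inclusion of \LogDCFL{} in \NLogspace{} remains open.
It would imply that the observations of~\cite{AB18} recognize all the languages of Theorem~\ref{thm_obs}.
Our exponent $3/2$ comes from one constraint: two cells that depend on each other cannot share a register unless a real cell lies between them.
Otherwise a wrong read could spoil the very register that is meant to detect it.
Relaxing this constraint is the natural way to lower the exponent.

The method does not cover all context-free languages.
A virtual cell must be closed with a recomputed word, and a freely guessed part of a parse tree cannot be recomputed in this way.

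Finally, one may ask whether the guesses can be removed.
An aborted run may leave the registers altered, whereas a non-deterministic catalytic machine must restore them on every run~\cite{BKLS18}.
The determinization of catalytic space~\cite{KMPS25} therefore does not apply.
A deterministic substitute for virtual cells would turn Theorems~\ref{thm_main} and~\ref{thm_ram} into bounds on deterministic space.

\end{document}
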